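\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{lemm}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{exam}[equation]{Example}
\newtheorem{algo}[equation]{Algorithm}

\newcommand\crs{\operatorname{cr}}
\newcommand\pr{\operatorname{pr}}
\newcommand\eps{\varepsilon}
\newcommand\cc{\mathtt{c}}
\newcommand\tl{\mathtt{t}}
\newcommand\WL[1]{\Vert#1\Vert}

\title[Shortening braid words]{Shortening braid words is NP-complete\\ for a fixed number of strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A braid word is minimal if no equivalent word in the Artin generators is shorter, that is, if its diagram has as few crossings as possible. Paterson and Razborov proved in 1991 that recognizing non-minimal words is NP-complete when the number of strands is part of the input, and the case of a fixed braid group has remained open. We show that the problem is NP-complete in $B_n$ for every sufficiently large fixed~$n$. So, unless $\mathrm{P}=\mathrm{NP}$, no normal form computable in polynomial time minimizes the number of crossings in these groups.
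\end{abstract}

\maketitle

Garside's solution of the Word Problem for braids~\cite{Gar} has grown into a general calculus, whose algorithms are laid out by Dehornoy and Gebhardt in~\cite{DG}. In a fixed braid group~$B_n$, these algorithms compute symmetric normal decompositions in quadratic time, and such decompositions are shortest when every simple braid counts as one letter~\cite{Cha}. They do not minimize the number of crossings, that is, the length in the Artin generators. In 1991, Paterson and Razborov~\cite{PR} showed that deciding whether a braid word can be shortened is NP-complete. However, their proof encodes a choice by a permutation of the strands, so it needs an unbounded number of strands and gives no information about any single group~$B_n$.

The status of the problem for fixed~$n$ is asked for in \cite[\S1.9.2]{Grb}; see also \cite[Open Problem~19]{BB}. The available results pointed to a positive solution. Shortest words can be found in polynomial time in~$B_3$ \cite{Ber,Sab,Wie}, in Artin--Tits groups of large type~\cite{HR}, and more generally in all Artin--Tits groups with no subdiagram of type $\mathsf A_3$ or~$\mathsf B_3$~\cite{BCH}. An unpublished preprint of Tatsuoka, which we have not seen, is sometimes quoted as claiming a polynomial algorithm for every fixed~$n$. Here we prove that such an algorithm would imply $\mathrm P=\mathrm{NP}$.

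\begin{main}
For each fixed $n\ge10^{14}$, deciding whether an $n$-strand braid word is equivalent to a shorter one is NP-complete.
\end{main}

We make no attempt to optimize the bound. The proof builds diagrams in which nine strands, the \emph{runners}, travel among a fixed number of auxiliary strands. Up to isotopy the runners lie in a tube that no other strand enters, so the whole braid depends on their motion only through the braid they form among themselves. In a short diagram, on the other hand, they cannot afford to gather. They must follow prescribed lanes, and their only freedom is a choice at certain switches. Shortening the diagram then amounts to setting the switches so as to produce a given $9$-strand braid, which is NP-hard.

There are five sections. Section~\ref{S:Setting} fixes the notation and recalls two known ingredients, cabling and subset products. In Section~\ref{S:Check}, we show that one additional strand can force every short representative of a braid to pass through a given sequence of checkpoints. Section~\ref{S:Yard} describes the lanes and switches combinatorially, and Section~\ref{S:Real} realizes them by braid words. Section~\ref{S:Main} completes the reduction and derives some consequences, among which the unconditional fact that shortest words in these groups cannot be chosen so as to fellow travel.

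\section{The general setting}\label{S:Setting}

This section collects the background. The ideas in it are not new, but the statements are needed in a precise form, so we include the short proofs.

\subsection{Braid words}

An \emph{$n$-strand word} is a word in the letters $\sigma_1^{\pm1},\dots,\sigma_{n-1}^{\pm1}$. In~$\sigma_i$, the strand coming from the right passes in front. We write $|w|$ for the length of~$w$, and $w\equiv w'$ when $w$ and $w'$ represent the same braid. The word~$w$ is \emph{minimal} if $w'\equiv w$ implies $|w'|\ge|w|$.

Strands are identified by their initial positions. For two strands $a,a'$, let $\crs_w(a,a')$ be the number of their crossings in~$w$, counted with signs. It depends only on the braid, and so does the exponent sum of~$w$. In particular, equivalent words have lengths of the same parity. Deleting a given set of strands takes equivalent words to equivalent words.

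The pure braid group~$PB_n$ is generated by the braids
\[A_{p,q}=\sigma_{q-1}\cdots\sigma_{p+1}\,\sigma_p^2\,\sigma_{p+1}^{-1}\cdots\sigma_{q-1}^{-1}\qquad(p<q).\]
Deleting strands takes $A_{p,q}$ to the corresponding generator if $p$ and~$q$ are both kept, and to~$1$ otherwise. It takes the central full twist~$\Delta_n^2$, whose exponent sum is $n(n-1)$, to the full twist. We refer to~\cite{Bir} for these facts.

\subsection{Weights and cables}

Suppose that each strand~$a$ has a positive integer \emph{weight}~$\mu(a)$. The \emph{cost} of a crossing of $a$ and~$a'$ is $\mu(a)\mu(a')$, and $\WL w$ denotes the total cost of the crossings of~$w$. The \emph{cable}~$\widehat w$ is obtained by replacing each strand~$a$ with $\mu(a)$ parallel strands. Then $|\widehat w|=\WL w$ holds, and equivalent words have equivalent cables. The use of cables to make crossings expensive comes from~\cite{PR}.

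\begin{lemm}\label{L:Cable}
If $u\equiv\widehat w$, then one can keep one strand of each cable in~$u$ so that the resulting word~$w'$ satisfies $w'\equiv w$ and $\WL{w'}\le|u|$.
\end{lemm}

\begin{proof}
Every choice gives $w'\equiv w$. Choose the strands uniformly and independently. A crossing of~$u$ between distinct cables $a,a'$ survives with probability $1/(\mu(a)\mu(a'))$, so the expectation of~$\WL{w'}$ is at most~$|u|$.
\end{proof}

\subsection{Subset products}

Frenkel, Nikolaev, and Ushakov~\cite{FNU} showed that the subset sum problem is NP-complete in~$B_n$ for $n\ge7$. We use the following variant. The braids $A_{1,2}$ and $A_{2,3}$ freely generate a subgroup of~$PB_3$, so the braids
\begin{equation}\label{E:Free}
f_r=A_{1,2}^{\,r}\,A_{2,3}\,A_{1,2}^{-r-1}\qquad(r\ge1)
\end{equation}
are a basis of a free subgroup. They have exponent sum~$0$.

\begin{lemm}\label{L:Subset}
The following problem is NP-hard: given words $v_1,\dots,v_m,h$ in the generators~$A_{p,q}^{\pm1}$ of~$PB_9$, all of exponent sum~$0$, decide whether $h\equiv v_1^{z_1}\cdots v_m^{z_m}$ holds for some $z_1,\dots,z_m$ in~$\{0,1\}$.
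\end{lemm}

\begin{proof}
We reduce from Exact Cover~\cite{Kar}, stated as follows: given subsets $C_1,\dots,C_q$ of $\{1,\dots,p\}$, is there $z$ in $\{0,1\}^p$ with $\sum_{i\in C_j}z_i=1$ for every~$j$? The group~$PB_9$ contains $PB_3\times PB_3\times PB_3$. Let $f_r^{(0)},f_r^{(1)},f_r^{(2)}$ be the copies of~$f_r$ in the three factors. Put $y_{j,i}=f_{jp+i}^{(j\bmod2)}$ for $0<j<q$, and $y_{0,i}=y_{q,i}=1$. For $1\le j\le q$ and $1\le i\le p$, let $v_{j,i}$ be $y_{j-1,i}^{-1}\,y_{j,i}$, multiplied by $f_j^{(2)}$ if $i\in C_j$. List these words by increasing~$j$, with $i$ increasing for odd~$j$ and decreasing for even~$j$. Put $h=f_1^{(2)}\cdots f_q^{(2)}$.

If a product of the $v_{j,i}^{z_{j,i}}$ equals~$h$, counting the exponents of the free generators shows that $z_{j,i}$ is independent of~$j$ and solves the instance. Conversely, for a solution~$z$, take $z_{j,i}=z_i$. The letters~$y_{j,i}$ introduced in round~$j$ are cancelled in the reverse order in round~$j+1$, and what remains is~$h$.
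\end{proof}

\section{Imposing checkpoints}\label{S:Check}

A short representative of a braid need not resemble the diagram one started with. In this section we obtain some control on it by adding one strand, the \emph{rope}, which winds many times around selected groups of strands. We state the result in Subsection~\ref{SS:Marked}, define a coordinate that measures the winding in Subsection~\ref{SS:Wind}, and conclude in Subsection~\ref{SS:Proof}. Throughout, $n$ is fixed, and the constants in $O(\cdot)$ depend on~$n$ only.

\subsection{Marked words}\label{SS:Marked}

\begin{defi}
A \emph{marked word} is a word~$w$ on $n$ weighted strands, together with prefixes $y_0,\dots,y_\nu$ of nondecreasing lengths, called \emph{checkpoints}, and a list of \emph{clusters} for each of them. A cluster at~$y_t$ is a set~$S$ of strands that occupy consecutive positions at the end of~$y_t$. We require that some strand in~$S$ and some strand outside~$S$ never cross each other in~$w$.

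A word~$w'\equiv w$ \emph{passes the checkpoints} if it has prefixes $x_0,\dots,x_\nu$ of nondecreasing lengths such that, for every~$t$ and every cluster~$S$ at~$y_t$,
\begin{itemize}
\item[(C1)] the strands of~$S$ occupy consecutive positions at the end of~$x_t$;
\item[(C2)] for $a\notin S$, the number $\crs_{x_t}(a,a')-\crs_{y_t}(a,a')$ is the same for all $a'\in S$.
\end{itemize}
\end{defi}

Add the rope in position~$n+1$, with weight~$1$. For a cluster~$S$ in positions $p,\dots,q$, put
\begin{equation}\label{E:Rope}
\lambda_S=\sigma_p\cdots\sigma_q\,\sigma_q\cdots\sigma_p,\qquad
R_S=(\sigma_n\cdots\sigma_p)\,\lambda_S^N\,(\sigma_{p-1}\cdots\sigma_1)(\sigma_1\cdots\sigma_n).
\end{equation}
In~$R_S$, the rope travels to the left in front of all strands, stops on its way to circle~$S$ exactly $N$ times, and returns behind all strands. Given integers $b$ and~$N$, let $w^\sharp$ be obtained from~$w$ by inserting $(R_{S_1}\cdots R_{S_r})^{b+1}$ at each checkpoint, where $S_1,\dots,S_r$ are the clusters at that checkpoint.

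\begin{prop}\label{P:Check}
There is an integer~$C_0$, depending on~$n$ only, with the following property. Assume that $w$ is a marked word with $J$ clusters in total, that $b\ge\WL w$, and that $N=C_0\Lambda^2$ with $\Lambda=(b+1)(J+1)$. Assume $u\equiv w^\sharp$ and $\WL u\le\WL{w^\sharp}$. Then the word~$\bar u$ obtained by deleting the rope passes the checkpoints, and we have
\[\WL w-\WL{\bar u}\ge\WL{w^\sharp}-\WL u.\]
\end{prop}

\subsection{Measuring the winding of the rope}\label{SS:Wind}

For $z$ in~$B_{n+1}$, write $\bar z$ for the braid obtained by deleting the rope, and view $B_n$ as a subgroup of~$B_{n+1}$. The pure braids~$z$ with $\bar z=1$ form a free group~$F$. It is the fundamental group of the $n$-punctured disk, and conjugation by~$B_n$ is the natural action of mapping classes~\cite{Bir}.

For $x$ in~$B_n$, let $T_x$ be the oriented graph whose vertices are the braids~$z$ with $\bar z=x$, with an edge from~$z$ to~$z\sigma_i$ whenever this last crossing involves the rope. The group~$F$ acts freely on~$T_x$ by left multiplication. The quotient has one vertex for each position of the rope, and two edges between consecutive positions, passing on either side of a puncture. It is a deformation retract of the punctured disk, and $T_x$ is its universal cover. So $T_x$ is a tree. A path that follows the orientation never backtracks, hence is a geodesic.

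An element $\gamma\ne1$ of~$F$ translates an axis in each tree~$T_x$. Let $\pr$ denote the projection to that axis. For $z$ in~$T_x$, define $\theta_\gamma(z)$ to be the signed distance from $\pr(x)$ to~$\pr(z)$, divided by the translation length of~$\gamma$ in~$T_x$. This defines $\theta_\gamma$ on all of~$B_{n+1}$, with $\theta_\gamma(1)=0$ and $\theta_\gamma(\gamma z)=\theta_\gamma(z)+1$. On each tree, $\theta_\gamma$ is $1$-Lipschitz and monotone along geodesics. It is an elementary substitute for the annular projections of Masur and Minsky~\cite{MM}, and Step~2 below plays the role of Behrstock's inequality~\cite{Beh}.

\begin{lemm}\label{L:Lip}
We have $\theta_\gamma(z\sigma)=\theta_\gamma(z)+O(1)$, uniformly in~$\gamma$, in~$z$, and in the letter~$\sigma$.
\end{lemm}

\begin{proof}
This is clear if $\sigma$ involves the rope. Otherwise we have $z\in T_x$ and $z\sigma\in T_{xs}$ for some letter~$s$ of~$B_n$. Define $\phi:T_x\to T_{xs}$ by $\phi(v)=v\,\sigma_p\cdots\sigma_n\,s$, where $p$ is the final position of the rope in~$v$. This map commutes with~$F$, sends $x$ to~$xs$, and moves each braid by at most $n+1$ in the word metric.

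The distance in a tree between two vertices $v,v'$ depends only on $v^{-1}v'$ and on the final position of the rope in~$v$. So vertices of one tree at bounded word distance are at bounded tree distance. It follows that $\phi(z)$ is within $O(1)$ of~$z\sigma$ in~$T_{xs}$. It also follows that $\phi$ and the analogous map for~$s^{-1}$ are Lipschitz and mutually inverse up to a bounded error, with constants depending on~$n$ only. Thus $\phi$ is a quasi-isometry with uniform constants, and it is enough to prove $\theta_\gamma(\phi(z))=\theta_\gamma(z)+O(1)$.

A quasi-isometry of trees sends a geodesic into a bounded neighborhood of the geodesic joining the images of its ends, so it preserves centers of tripods up to a bounded error. Now $\pr(v)$ is the center of the tripod spanned by $\gamma^{-1}v,v,\gamma v$. Hence $\phi(\pr(v))$ is within~$O(1)$ of $\pr(\phi(v))$, which gives
\begin{equation}\label{E:Proj}
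\theta_\gamma(\phi(\pr(v)))=\theta_\gamma(\phi(v))+O(1).
\end{equation}
For $o=\pr(x)$, we obtain $\theta_\gamma(\phi(o))=O(1)$. Let $r=\lfloor\theta_\gamma(z)\rfloor$. Then $\pr(z)$ lies between $\gamma^ro$ and~$\gamma^{r+1}o$. So $\phi(\pr(z))$ is within~$O(1)$ of the geodesic from $\gamma^r\phi(o)$ to~$\gamma^{r+1}\phi(o)$, on which $\theta_\gamma$ is $r+O(1)$. We conclude by~\eqref{E:Proj}.
\end{proof}

\subsection{Locating the checkpoints}\label{SS:Proof}

\begin{proof}[Proof of Proposition~\ref{P:Check}]
All crossings of the rope in~$w^\sharp$ are positive. If $\omega$ is the total cost of the negative crossings of the rope in~$u$, the invariance of~$\crs$ gives
\[\WL u-\WL{w^\sharp}=\WL{\bar u}-\WL w+2\omega.\]
This proves the announced inequality, as well as $\WL{\bar u}+2\omega\le b$. So all letters of~$u$ are positive crossings of the rope, with at most $b$ exceptions.

Call the factors~$\lambda_S^N$ of~$w^\sharp$ \emph{coils}. There are at most $\Lambda$ coils, and $O(\Lambda)$ letters outside them. Let $\lambda_i^N$ be the $i$th coil, and $z_i$ the prefix that precedes it. Put $\gamma_i=z_i\lambda_iz_i^{-1}$, an element of~$F$, and $\theta_i=\theta_{\gamma_i}$. The $i$th coil is an oriented path along the axis of~$\gamma_i$, on which $\theta_i$ increases by~$N$.

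\smallskip
\emph{Step 1: the other coils have little effect on~$\theta_i$.} We claim that $\gamma_i$ and $\gamma_j$ do not commute for $i\ne j$. Otherwise they are powers of one element of~$F$. Their images in the abelianization~$\mathbb Z^n$ are the indicator vectors of their clusters, so $\gamma_i=\gamma_j$ and both have the same cluster~$S$. Choose $a\in S$ and $a'\notin S$ that never cross, and delete all strands except $a,a'$ and the rope. Then $w^\sharp$ becomes an oriented path, hence a geodesic, in the tree~$T_1$ associated with two strands. Both coils lie on the axis of the image of~$\gamma_i$, so the part between them does too. That part contains a crossing of the rope with~$a'$, whereas the axis contains none. This proves the claim.

In a free action on a tree, the axes of two non-commuting elements share a segment no longer than the sum of their translation lengths, since otherwise a commutator would fix a point. In the tree containing the $j$th coil, $\gamma_j$ has translation length at most~$2n$. So $\theta_i$ varies by at most $2n+1$ along that coil. With Lemma~\ref{L:Lip}, we deduce that, on the prefixes of~$w^\sharp$, the value of~$\theta_i$ is $O(\Lambda)$ before the $i$th coil and $N+O(\Lambda)$ after it.

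\smallskip
\emph{Step 2: for a prefix~$z$ of~$u$, the inequality $\theta_{i+1}(z)\ge N/3$ implies $\theta_i(z)\ge2N/3$.} If $z$ is a prefix of~$u$ or of~$w^\sharp$, then $\bar z$ has length at most~$b$. Moving the rope to position~$n+1$ and multiplying by~$\bar z^{-1}$ gives a vertex~$z^\circ$ of~$T_1$ at word distance at most $n+b$ from~$z$. By Lemma~\ref{L:Lip}, we have $\theta_j(z^\circ)=\theta_j(z)+O(\Lambda)$ for all~$j$.

Each of the conditions $\theta_i\ge3N/4$ and $\theta_{i+1}\ge N/4$ defines one side of an edge in~$T_1$. Removing two edges from a tree leaves at most three components, so one of the four combinations of these conditions and their negations never occurs. For large~$C_0$, three combinations do occur by Step~1. Neither condition holds at~$1$, only the first holds at~$z_{i+1}^\circ$, and both hold at $(w^\sharp)^\circ$. Hence the second condition implies the first throughout~$T_1$. Applying this to~$z^\circ$ gives the result for large~$C_0$.

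\smallskip
\emph{Step 3: one cluster.} Let $\alpha_i$ and $\beta_i$ be the first instants at which $\theta_i$ is at least $N/3$ and $2N/3$, respectively, along~$u$. They exist by Step~1, and Step~2 gives $\alpha_i\le\beta_i\le\alpha_{i+1}$. Between $\alpha_i$ and~$\beta_i$, the function~$\theta_i$ gains at least $N/3-O(1)$. The exceptional letters account for~$O(b)$, and they cut the rest into at most $b+1$ oriented paths. For large~$C_0$, one of these paths, lying in some tree~$T_x$, gains at least~$1$. Being a geodesic, it contains a full period of the axis. So, between $\alpha_i$ and~$\beta_i$, there is a prefix~$z$ of~$u$ followed by a positive word~$\lambda'$, made of crossings of the rope, such that
\begin{equation}\label{E:Period}
z\lambda'z^{-1}=\gamma_i=z_i\lambda_iz_i^{-1}.
\end{equation}

Let $S$ be the cluster of the $i$th coil, and $y=\bar z_i$ its checkpoint. By~\eqref{E:Period}, in~$\lambda'$ the rope crosses each strand of~$S$ exactly twice and crosses no other strand. So the strands of~$S$ are consecutive at the end of $x=\bar z$, which is~(C1). Moreover $\lambda'$ is, up to its starting point, the round loop about these strands. Now \eqref{E:Period} says that $y^{-1}x$ matches the round curves surrounding~$S$ at its two ends, up to homotopy, hence up to isotopy \cite[Proposition~1.10]{FM}. So $y^{-1}x$ can be drawn with the strands of~$S$ inside a tube that no other strand enters. Any other strand has the same signed number of crossings with all strands of the tube, which is~(C2).

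\smallskip
\emph{Step 4: all clusters of a checkpoint.} Step~3 attaches an instant of~$u$ to each coil, in the order of the coils. The coils of a checkpoint form $b+1$ successive rounds, each containing all its clusters. As $\bar u$ has at most $b$ letters, there is a round such that no letter of~$\bar u$ occurs between its first and last instants. The prefix~$x$ is then the same for all coils of that round, and we take it as~$x_t$.
\end{proof}

\section{Guiding routes along lanes}\label{S:Yard}

Where the projections of two strands cross, nothing local prevents one of them from continuing along the path of the other. We now describe a combinatorial device that rules this out. One of the two possible changes of path is made expensive by tolls. The other is made impossible by the obligation to meet an additional traveler, the \emph{inspector}. From now on, we put $k=9$ and $K=2k$.

\subsection{Routes and windows}

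Consider $K+1$ \emph{tracks}, numbered from~$1$, and two kinds of \emph{events}: the \emph{contacts}~$\cc_i$ with $1\le i\le K$, and the \emph{tolls}~$\tl_r$ with $1\le r\le K+1$.

\begin{defi}
A \emph{route} through a sequence of events specifies a track at the beginning and after each event. It \emph{takes part} in a contact~$\cc_i$ if it arrives on track $i$ or~$i+1$, and it may then leave on either of these tracks. In all other cases it keeps its track. Its \emph{charge} is the number of events~$\tl_r$ that occur while it is on the corresponding track~$r$.
\end{defi}

For $1\le j\le K$, put $\delta_j=\sigma_1\cdots\sigma_{j-1}$, and let $\pi_j(r)$ be the final position of the strand~$r$ of~$\delta_j$. Thus $\pi_j(1)=j$, $\pi_j(r)=r-1$ for $2\le r\le j$, and $\pi_j(r)=r$ for $r>j$. Define a sequence of events by
\begin{equation}\label{E:Window}
Y_j=\Big(\prod_{r\le K}\tl_r^{2(K-\pi_j(r))}\Big)(\cc_K\cdots\cc_2)(\cc_2\cdots\cc_j)\Big(\prod_{r\ne j+1}\tl_r\Big)(\cc_1\cdots\cc_K)\Big(\prod_{r\le K}\tl_r^{2r}\Big).
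\end{equation}
Its three groups of contacts are called the first, second, and third \emph{sweeps}. The second sweep is empty for $j=1$.

\begin{defi}
A \emph{window} is one of the sequences~$Y_j$, or one of the sequences $Z_i=\cc_iY_1$ with $i<K$. Its \emph{locks} are its two ends and the instants that follow each contact of the first sweep.

The route of the \emph{inspector} starts on track~$K+1$. It goes down to track~$2$ in the first sweep and up to track~$j+1$ in the second (with $j=1$ for~$Z_i$). In the third sweep, it stays on track~$j+1$ at~$\cc_j$ and goes up at each of $\cc_{j+1},\dots,\cc_K$.

A route is \emph{admissible} if it is not on the inspector's track at any lock, and it takes part in some contact in which the inspector takes part.
\end{defi}

\begin{lemm}\label{L:Lanes}
\textup{(i)} In every window, the inspector's route has charge~$0$, and no other route of charge~$0$ agrees with it at all locks.

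\textup{(ii)} Every admissible route has charge at least $2K+1$. In~$Y_j$, for each $r\le K$, exactly one admissible route of charge $2K+1$ starts on track~$r$, and it ends on track~$\pi_j(r)$.
\end{lemm}

\begin{proof}
The initial contact of~$Z_i$ does not involve track~$K+1$, so it is enough to treat~$Y_j$.

(i) The inspector pays no toll. The locks determine a route up to the end of the first sweep. To avoid the middle tolls, it must go up at every contact of the second sweep. To end on track~$K+1$, it must then behave like the inspector in the third sweep.

(ii) An admissible route starts on a track $r\le K$. If $r\ge2$, the lock after~$\cc_r$ in the first sweep forces it onto track~$r+1$, where it finishes that sweep. If $r=1$, it stays on track~$1$ until the third sweep. In each of the last two sweeps, a route can descend by at most one track, and in only one way, namely by going down at the first contact in which it takes part.

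For $2\le r\le j$, the route therefore ends on a track at least $r-1$. For $r>j$, it is not touched by the second sweep, so it ends on a track at least~$r$. For $r=1$, it must take part in one of $\cc_j,\dots,\cc_K$ in the third sweep. So it goes up at each of $\cc_1,\dots,\cc_{j-1}$, and it ends on a track at least~$j$.

In all cases the final track~$r'$ satisfies $\pi_j(r)\le r'\le K$, and exactly one admissible route has $r'=\pi_j(r)$. That route is not on track~$j+1$ at the middle tolls, so its charge is $2(K-\pi_j(r))+1+2\pi_j(r)=2K+1$. Any other one has charge at least $2(K-\pi_j(r))+2r'\ge2K+2$.
\end{proof}

We call the routes of Lemma~\ref{L:Lanes}(ii) the \emph{lanes} of~$Y_j$, numbered by their initial tracks. Between events, the $K$ lanes and the inspector occupy distinct tracks. At each contact two of them exchange tracks, with one exception: at the contact~$\cc_j$ of the third sweep, lane~$1$ and the inspector keep their tracks. The exchanges between lanes spell the word~$\delta_j$. In~$Z_i$, an admissible route of charge $2K+1$ chooses freely at the initial contact, and then follows a lane of~$Y_1$. So $Z_i$ is a switch between tracks $i$ and~$i+1$.

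\begin{exam}
For illustration, take $K=3$ and $j=2$, and write $\star$ for the inspector. The tracks are successively occupied as follows:
\[123\star\xrightarrow{\cc_3}12{\star}3\xrightarrow{\cc_2}1{\star}23\xrightarrow{\cc_2}12{\star}3\xrightarrow{\cc_1}21{\star}3\xrightarrow{\cc_2}21{\star}3\xrightarrow{\cc_3}213\star.\]
Lanes $1$ and~$2$ cross at~$\cc_1$. A route that changes there from lane~$1$ to lane~$2$ never meets the inspector. A route that changes from lane~$2$ to lane~$1$ has charge~$9$ instead of~$7$.
\end{exam}

\subsection{Programs}\label{SS:Prog}

A \emph{program} is a list $g=(g_0,\dots,g_m)$ of positive words in $\delta_2,\dots,\delta_K$, each representing a pure braid of~$B_K$. We associate with it the sequence of windows
\begin{equation}\label{E:Prog}
Z\,g_0\,Z\,g_1\cdots Z\,g_m\,Z\,Z_2,\qquad\text{where }Z=Z_1Z_3\cdots Z_{K-1}
\end{equation}
and each letter~$\delta_j$ stands for~$Y_j$.

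A \emph{selection} is a list $\eps=(\eps_0,\dots,\eps_m)$ of elements of~$\{0,1\}^k$. It determines routes through~\eqref{E:Prog} for $k$ \emph{runners}, which follow lanes in all windows. Runner~$a$ starts on track~$2a-1$, and uses the block~$Z$ preceding~$g_i$ to reach track $2a-1+\eps_i(a)$. In the last block~$Z$, runner~$1$ goes to track~$2$, and each runner $a\ge2$ to track~$2a-1$. In the final window~$Z_2$, runners $1$ and~$2$ exchange their tracks.

Let $g_i[\eps_i]$ be the positive $k$-strand word obtained from~$g_i$ by keeping the strands $2a-1+\eps_i(a)$, and put $g[\eps]=g_0[\eps_0]\cdots g_m[\eps_m]$. The successive exchanges between runners spell the word~$g[\eps]\sigma_1$. The initial and final tracks of the runners do not depend on~$\eps$.

\begin{lemm}\label{L:Select}
Assume that $k$ routes through~\eqref{E:Prog} have these initial and final tracks, and are admissible of charge $2K+1$ in every window. Then they are the routes of a selection.
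\end{lemm}

\begin{proof}
By Lemma~\ref{L:Lanes}, choices occur only at the initial contacts of the windows~$Z_i$. As each~$g_i$ is pure, the $a$th route is on track $2a-1$ or~$2a$ before and after each block~$Z$. Its tracks at the beginning of the words~$g_i$ define a selection, and its final track determines the remaining choices.
\end{proof}

\section{Realizing a program by braid words}\label{S:Real}

We now turn the routes of a selection into a marked word (Subsection~\ref{SS:Word}). Two properties are needed. The resulting braid should depend only on the braid formed by the runners (Subsection~\ref{SS:Tube}), and every short representative should make the runners follow lanes (Subsection~\ref{SS:Lower}). We use the constants
\[U=40,\quad D=10^4,\quad G=2D+4U(K+2)=23200,\quad E=10^5,\quad H=10^9.\]

\subsection{The construction}\label{SS:Word}

There are $G$ strands of weight~$H$, the \emph{posts}, numbered from left to right. There are also $k+1$ \emph{moving strands}: the inspector~$\star$, of weight~$E$, and the runners, of weight~$1$. For $0<s<G$, the \emph{inner gap}~$s$ is the space between the posts $s$ and~$s+1$. The \emph{outer gaps} $0$ and~$G$ lie beyond the posts $1$ and~$G$. A \emph{move} is a crossing of a moving strand with a post.

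Between events, track~$r$ is located in its \emph{home gap} $D+4Ur$. Each event is divided into \emph{steps}, during which the tracks are displaced. A toll~$\tl_r$ consists of two \emph{short} steps: track~$r$ goes one gap to the right and comes back, while the others stay in place. A contact~$\cc_i$ consists of four \emph{long} steps, with the following displacements from the home gaps.
\begin{equation}\label{E:Steps}
\begin{array}{l|ccccc}
&\text{start}&\text{step 1}&\text{step 2}&\text{step 3}&\text{step 4}\\\hline
\text{track }i&0&U&2U&U&0\\
\text{track }i+1&0&-U&-2U&-U&0\\
\text{other tracks}&0&U&0&U&0
\end{array}
\end{equation}
So tracks $i$ and~$i+1$ share a gap after step~2. Apart from these two tracks in steps 2 and~3, the intervals of gaps swept by distinct tracks in one step are at distance at least~$U$.

Fix a program~$g$, a selection~$\eps$, and a sign~$\eta=\pm1$. We define a word $w=w(\eps,\eta)$ as follows. The posts never cross one another. In each step, the moving strands, one after the other, go straight to the new gaps of their tracks, passing behind the posts. When two of them share a gap in the middle of a contact, they cross once positively if they exchange tracks. They cross twice positively otherwise, which happens only for the inspector and a runner in lane~$1$. As the only exception, runners $1$ and~$2$ cross with sign~$\eta$ in the final window. Thus the word formed by the runners alone is $g[\eps]\sigma_1^\eta$.

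We put a checkpoint at the beginning of~$w$ and after each step. Its clusters are the pairs of posts $\{s,s+1\}$, for all inner gaps~$s$ that contain no track. At a lock we add the cluster $\{s,\star,s+1\}$, where $s$ is the gap of the inspector. In both cases we say that gap~$s$ is \emph{tested}. As the posts never cross one another, $w$ is a marked word.

A window has at most $3K-2=52$ contacts. Let $P$ be $4U$ times its number of contacts, and put $Q=P+2(2K+1)$. In that window, the inspector makes $P$ moves and each runner makes $Q$ moves. Moreover, each runner crosses the inspector exactly twice. We have $P\le8320$ and $Q=P+74$, whence
\begin{equation}\label{E:Const}
Q<P+2U,\qquad Q<D,\qquad kQ<E,\qquad EP+kQ<H.
\end{equation}

The cost of a window is bounded by a constant. Take for~$b$ that constant times the number of windows, and take $N$ as in Proposition~\ref{P:Check}. Neither depends on $\eps$ or~$\eta$. Finally, let $X(\eps,\eta)$ be the cable of~$w(\eps,\eta)^\sharp$. Its number of strands is
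\[n_0=GH+E+k+1<10^{14}.\]
The numbers $b$ and~$J$ are linear in the number of windows, so $X(\eps,\eta)$ is computable in polynomial time. The runners, of weight~$1$, remain single strands. For an $n_0$-strand word~$u$, we write $u^\flat$ for the word formed by the runners alone.

\subsection{Comparing two selections}\label{SS:Tube}

\begin{prop}\label{P:Tube}
\textup{(i)} The number $|X(\eps,\eta)|-|g[\eps]|$ does not depend on $\eps$ or~$\eta$.

\textup{(ii)} There is a homomorphism $\psi:PB_k\to B_{n_0}$, independent of the program, such that any two words $X=X(\eps,\eta)$ and $X'=X(\eps',\eta')$ satisfy $X^{-1}X'=\psi((X^\flat)^{-1}X'^\flat)$ in~$B_{n_0}$. In particular, $X^\flat\equiv X'^\flat$ implies $X\equiv X'$.
\end{prop}

\begin{proof}
(i) The numbers of moves, and of crossings between runners and the inspector, do not depend on $\eps$ or~$\eta$. Neither does the cost of a word~$R_S$. There remain the $|g[\eps]|+1$ crossings between runners.

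(ii) We represent $w(\eps,\eta)^\sharp$ by a motion of points in the $(x,y)$-plane, where positions are read on the $x$-axis and larger~$y$ means in front. Post~$s$ stays at $(s-\frac12,3)$, and the moving strands stay in the rectangle $\Pi=[0,G]\times[-2,2]$. Put $\Theta=[1,G-1]\times[-\frac14,\frac14]$. In each window, call \emph{return} the period that begins after the last lock of the first sweep and ends with the third sweep.

Outside the returns, the inspector crosses runners only in the first sweep, where it passes in front. So, at those times, we may keep the runners in~$\Theta$ and let the inspector move on the line $y=1$, in a way that does not depend on $\eps$ or~$\eta$.

The motion of the rope can also be chosen independent of $\eps$ and~$\eta$. In~$R_S$, it goes left along $y=4$, circles~$S$ on its way, and comes back around the outside of~$\Pi$. If $S$ consists of two posts, their gap is empty, and the circles can be drawn in the half-plane $y>2$. If $S$ also contains the inspector, their gap contains no runner, and the circles can be drawn in $y>\frac12$. So the rope never enters~$\Theta$. A return contains no lock, so the rope does not enter~$\Pi$ during a return.

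During a return, we may therefore replace the motion inside~$\Pi$ with any other that has the same ends and represents the same braid. This braid is obtained by deleting the unoccupied lanes from
\begin{align*}
(\sigma_2\cdots\sigma_j)(\sigma_1\cdots\sigma_{j-1})\,\sigma_j^2\,(\sigma_{j+1}\cdots\sigma_K)
&\equiv(\sigma_1\cdots\sigma_j)(\sigma_1\cdots\sigma_K)\\
&\equiv\sigma_1\,(\sigma_1\cdots\sigma_K)\,\delta_j,
\end{align*}
where the inspector starts in position~$2$. Both equivalences follow from the relation $\sigma_{i+1}(\sigma_1\cdots\sigma_p)\equiv(\sigma_1\cdots\sigma_p)\sigma_i$, valid for $i<p$. In the last expression, the inspector goes to the far left in front of the runners, then to the far right behind all of them, and only then do the runners cross one another. We realize this by sending the inspector once around~$\Theta$, along a fixed path in~$\Pi$. The runners stay in~$\Theta$, and perform their own motion while the inspector is to the right of~$\Theta$.

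After these replacements, the runners never leave~$\Theta$. All other points stay outside~$\Theta$ and follow a motion independent of $\eps$ and~$\eta$. Hence two of our braids differ by the quotient of their runner braids, a pure braid, performed inside~$\Theta$ while the other points rest in their final positions. The final positions do not depend on the program. Cabling gives~$\psi$.
\end{proof}

\subsection{Bounding the length from below}\label{SS:Lower}

The \emph{post cost} of a word is the total cost of its crossings that involve a post. It is a multiple of~$H$. In a window of~$w(\eps,\eta)$, it equals $H(EP+kQ)$.

\begin{lemm}\label{L:Rigid}
Assume that $w'$ passes the checkpoints of $w=w(\eps,\eta)$. Then its post cost is at least that of~$w$. In case of equality, the posts never cross one another in~$w'$, and there is a selection~$\eps'$ such that, at every checkpoint, each runner is in the gap that $\eps'$ prescribes.
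\end{lemm}

\begin{proof}
The first and last checkpoints are the two ends of~$w$, so we may assume that $x_0$ is empty and $x_\nu=w'$. The prefixes~$x_t$ then cut $w'$ into steps and windows. Consider a window of~$w'$ whose post cost is at most $H(EP+kQ)$. We show that equality holds, that the posts do not cross one another, and that each runner follows an admissible route of charge $2K+1$. The lemma then follows from Lemma~\ref{L:Select}, since $w'$ and~$w$ induce the same permutation.

\smallskip
\emph{The posts.} A crossing of two posts costs~$H^2$, which is too much by~\eqref{E:Const}. So their order is constant in the window. Every inner gap is tested either before or after the first step of a contact. By~(C1), the posts $s$ and~$s+1$ are thus neighbors among the posts, for every~$s$. So the posts are in their natural order or in the reverse one. In either case the gap of a moving strand is well defined, and a move changes it by one.

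By~(C1), no runner is in a tested gap at a checkpoint, and the inspector is in no gap tested by a pair of posts. At a lock, with cluster $\{s,\star,s+1\}$, the inspector is in gap $s-1$, $s$, or~$s+1$. The gaps $s\pm1$ are tested by pairs, so it is in gap~$s$. In particular, at every checkpoint, each moving strand is in an outer gap or in the gap of a track.

\smallskip
\emph{Jumps.} Consider a moving strand that avoids the outer gaps throughout the window. Say that it \emph{jumps} in a step if no track has the same initial and final gaps as the strand. In a long step, its initial and final gaps differ by an odd multiple of~$U$, and \eqref{E:Steps} shows that they differ by exactly~$U$ only along a track. So the strand makes at least $U$ moves, and at least $3U$ if it jumps. A jump in a short step takes at least $4U-1$ moves. Hence a strand that jumps makes at least $P+2U>Q$ moves in the window. A strand that never jumps follows a route, and its number of moves is at least $P$ plus twice the charge of that route.

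\smallskip
\emph{The inspector.} All gaps swept by tracks are at distance at least~$D$ from the outer gaps. The inspector starts on a track, so reaching an outer gap would take it more than $P$ moves. Thus it makes at least $P$ moves in every case. One more move would exceed the allowed cost, because $E>kQ$. So it makes exactly $P$ moves. By Lemma~\ref{L:Lanes}(i) it follows its prescribed route and, having no move to spare, it stays in each step within the interval swept by its track.

\smallskip
\emph{The runners.} Let $a$ be a runner that makes at most $Q$ moves, and let $s_0$ be the home gap of track~$K+1$. At both ends of the window, the clusters include $\{s_0,\star,s_0+1\}$ and all pairs $\{s,s+1\}$ with $s_0<s<G$. By~(C2), for each post $s\ge s_0$, the number $\crs(a,\star)-\crs(a,s)$ has the same value in $w'$ as in~$w$ at each of these two checkpoints. In~$w$, this number increases by~$2$ across the window: $a$ crosses the inspector twice positively, whereas it always passes behind post~$s$, and starts and ends on its left. So the number also increases by~$2$ in~$w'$. If $a$ did not cross the inspector in the window, it would have to cross each of these posts, and there are more than $D>Q$ of them. Hence $a$ crosses the inspector.

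Since $Q<D$, it follows that $a$ avoids the outer gaps. It does not jump, so it follows a route, which is not on the inspector's track at any lock. Consider a step in which $a$ crosses the inspector; at that moment they are in the same gap. If the intervals swept by their tracks were at distance at least~$U$, the detour would bring the number of moves of~$a$ to at least $P+2U>Q$. So their routes are on the same track, or take part in the same contact. As they start on different tracks, they take part in a common contact in both cases.

The route of~$a$ is therefore admissible. By Lemma~\ref{L:Lanes}(ii), its charge is $2K+1$ and $a$ makes exactly $Q$ moves. Thus every runner makes at least $Q$ moves, and the bound on the post cost forces equality for all of them.
\end{proof}

\begin{prop}\label{P:Lower}
Assume $u\equiv X(\eps,\eta)$ and $|u|=|X(\eps,\eta)|-d$ with $d\ge0$. Then there is a selection~$\eps'$ satisfying
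\[|g[\eps']|+1\le|u^\flat|\le|g[\eps]|+1-d.\]
If the first inequality is an equality and $u^\flat$ is positive, then $u^\flat$ is the word~$g[\eps']\sigma_1$.
\end{prop}

\begin{proof}
Put $w=w(\eps,\eta)$. By Lemma~\ref{L:Cable} and Proposition~\ref{P:Check}, deleting suitable strands of~$u$ gives a word~$w'$ that passes the checkpoints and satisfies $\WL{w'}\le\WL w-d$. The runners still form the word~$u^\flat$ in~$w'$. Let $\xi$ be the post cost of~$w'$ minus that of~$w$. By Lemma~\ref{L:Rigid}, it is a nonnegative multiple of~$H$. The crossings between runners and the inspector are all positive in~$w$, so $w'$ has at least as many. Therefore we have
\[\xi+|u^\flat|\le|g[\eps]|+1-d,\]
which gives the second inequality. Now $|u^\flat|$ is at least the exponent sum of~$u^\flat$, namely $|g[\eps]|+\eta$. This implies $\xi\le2$, whence $\xi=0$.

Let $\eps'$ be the selection provided by Lemma~\ref{L:Rigid}. Between events, the runners of~$w'$ lie in distinct gaps, in the order prescribed by~$\eps'$. This order changes by an adjacent transposition for each letter of~$g[\eps']\sigma_1$, in distinct events. Each such event contains a letter of~$u^\flat$, which gives the first inequality. In case of equality there is no other letter, so $u^\flat$ coincides with $g[\eps']\sigma_1$ up to signs.
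\end{proof}

\section{Recognizing minimal words}\label{S:Main}

It remains to encode the problem of Lemma~\ref{L:Subset} by a program. We do this in Subsection~\ref{SS:Red}, and we draw consequences in Subsection~\ref{SS:Cons}. Below, $\Delta$ stands for~$\Delta_k$, and $\mathbf0,\mathbf1$ are the two constant elements of~$\{0,1\}^k$.

\subsection{The reduction}\label{SS:Red}

\begin{lemm}\label{L:Encode}
From a word~$v$ in the generators~$A_{p,q}^{\pm1}$ of~$PB_k$, one can compute in polynomial time an integer~$\kappa(v)$ and a positive word~$\Gamma_v$ in $\delta_2,\dots,\delta_K$ that represents a pure braid and satisfies
\[\Gamma_v[\mathbf0]\equiv\Delta^{2\kappa(v)},\qquad\Gamma_v[\mathbf1]\equiv v\,\Delta^{2\kappa(v)},\qquad|\Gamma_v[e]|>k(k-1)\kappa(v)\ \text{ for }e\ne\mathbf0,\mathbf1.\]
\end{lemm}

\begin{proof}
Consider the submonoid of $B_K/\langle\Delta_K^2\rangle$ generated by $\delta_2=\sigma_1$ and~$\delta_K$. It contains~$\delta_K^{-1}$, because $\delta_K^K=\Delta_K^2$. So it contains each $\sigma_i=\delta_K^{i-1}\sigma_1\delta_K^{1-i}$, and then each~$\sigma_i^{-1}$, because $\sigma_i^{-1}\Delta_K^2$ is a positive braid. Hence it is the whole group. For each letter~$A_{p,q}^{\pm1}$ of~$PB_K$, fix a positive word in $\delta_2,\delta_K$ that represents it up to a power of~$\Delta_K^2$.

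Let $l$ be the number of letters of~$v$, and let $\tilde v$ be obtained from~$v$ by replacing each $A_{p,q}$ with~$A_{2p,2q}$. Let $M$ be the product, in some order, of all generators~$A_{p,q}$ of~$PB_K$ with $q-p$ odd. Substitute the fixed words for the letters of $\tilde vM^{l+1}$, and call the result~$\Gamma_v$. Then we have $\Gamma_v\equiv\tilde vM^{l+1}\Delta_K^{2\kappa(v)}$, which defines~$\kappa(v)$.

Keeping the odd strands kills $\tilde v$ and~$M$. Keeping the even strands turns $\tilde v$ into~$v$ and kills~$M$. For every other~$e$, strands of both parities are kept. Then $M^{l+1}$ contributes at least $2l+2$ to the exponent sum, and $\tilde v$ at least~$-2l$.
\end{proof}

\begin{algo}[Reduction]\label{A:Red}\leavevmode

\noindent\textbf{Input:} An instance $v_1,\dots,v_m,h$ of the problem of Lemma~\ref{L:Subset}

\noindent\textbf{Output:} An $n_0$-strand word
\begin{itemize}
\item[1:] $g_0:=\Gamma_{hA_{1,2}}$, and $g_i:=\Gamma_{v_i}$ for $1\le i\le m$
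\item[2:] $\eps^*:=(\mathbf1,\mathbf0,\dots,\mathbf0)$
\item[3:] \textbf{return} the word $X(\eps^*,-1)$ associated with the program $(g_0,\dots,g_m)$
\end{itemize}
\end{algo}

\begin{prop}\label{P:Red}
Algorithm~\ref{A:Red} runs in polynomial time. Its output is non-minimal if and only if the instance has a solution.
\end{prop}

\begin{proof}
The running time follows from Lemma~\ref{L:Encode} and Subsection~\ref{SS:Word}. Let $\kappa$ be the sum of the integers attached to $g_0,\dots,g_m$ by Lemma~\ref{L:Encode}, and put $\ell=k(k-1)\kappa$. The length of a positive word is its exponent sum, and $hA_{1,2}$ has exponent sum~$2$. So every selection~$\eps$ satisfies $|g[\eps]|\ge\ell$. Equality holds exactly when $\eps_0=\mathbf0$ and each other~$\eps_i$ is constant, say with value~$z_i$, and then we have
\begin{equation}\label{E:Prod}
g[\eps]\equiv v_1^{z_1}\cdots v_m^{z_m}\Delta^{2\kappa}.
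\end{equation}
Let $X$ be the output. We have $g[\eps^*]\equiv h\sigma_1^2\Delta^{2\kappa}$, whence $|g[\eps^*]|=\ell+2$ and $X^\flat\equiv h\Delta^{2\kappa}\sigma_1$.

Assume that the instance has a solution, and let $\eps$ be the corresponding selection. By~\eqref{E:Prod}, we have $g[\eps]\sigma_1\equiv X^\flat$. By Proposition~\ref{P:Tube}, the word $X(\eps,+1)$ is equivalent to~$X$ and has two letters fewer.

Conversely, assume $u\equiv X$ and $|u|<|X|$. By parity, we have $|u|\le|X|-2$. Proposition~\ref{P:Lower} provides a selection~$\eps'$ with
\[\ell+1\le|g[\eps']|+1\le|u^\flat|\le\ell+1.\]
The exponent sum of~$u^\flat$ is $\ell+1$ as well, so $u^\flat$ is positive, and therefore equal to~$g[\eps']\sigma_1$. We obtain $|g[\eps']|=\ell$ and $g[\eps']\equiv h\Delta^{2\kappa}$. By~\eqref{E:Prod}, the instance has a solution.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The problem is in NP, since a shorter word can be guessed and its equivalence with the input checked in quadratic time \cite{DG,Eps}. It is NP-hard in~$B_{n_0}$ by Lemma~\ref{L:Subset} and Proposition~\ref{P:Red}. For $n>n_0$, deleting the last $n-n_0$ strands shows that an $n_0$-strand word is minimal in~$B_n$ if and only if it is minimal in~$B_{n_0}$.
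\end{proof}

\subsection{Consequences}\label{SS:Cons}

\begin{coro}
Fix $n\ge10^{14}$.

\textup{(i)} Given an $n$-strand word and an integer~$L$, deciding whether the braid has a diagram with at most $L$ crossings is NP-complete. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm computes minimal words in~$B_n$, or even their lengths.

\textup{(ii)} Recognizing non-minimal words in the standard generators is NP-hard in every finitely generated Artin--Tits group that has $B_n$ as a standard parabolic subgroup. It is NP-complete if that group is of spherical type, in particular in types $\mathsf B_n$ and~$\mathsf D_n$.
\end{coro}

\begin{proof}
For (i), take $L$ to be the length of the word minus one. For (ii), Charney and Paris~\cite{CP} proved that a standard parabolic subgroup is convex with respect to the standard generators, so a word in its generators is minimal in the subgroup if and only if it is minimal in the whole group. In spherical type, the Word Problem is solvable in quadratic time~\cite{DG}.
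\end{proof}

Garside normal forms are easy to update because the normal paths to two neighboring elements stay uniformly close in the Cayley graph. Our construction shows, with no complexity assumption, that no choice of minimal words has this property, even up to reparametrization.

\begin{prop}
For $n\ge10^{14}$, there are a braid~$\alpha$ and a sequence of braids~$\beta_r$ in~$B_n$ such that the least Hausdorff distance between a geodesic from $1$ to~$\beta_r$ and a geodesic from $1$ to~$\beta_r\alpha$, in the Cayley graph for the Artin generators, tends to infinity with~$r$.
\end{prop}

\begin{proof}
Minimal words for elements of~$B_{n_0}$ involve no further strand, so we may work in~$B_{n_0}$. For $r\ge2$, consider the program $g=(\Gamma_{f_r},\Gamma_{f_r^{-1}f_1})$, with $f_r$ as in~\eqref{E:Free}. Let $\beta_r$ and $\beta'_r$ be represented by $X((\mathbf0,\mathbf0),+1)$ and $X((\mathbf1,\mathbf1),+1)$. By Proposition~\ref{P:Tube}, we have $\beta'_r=\beta_r\alpha$ with $\alpha=\psi(\sigma_1^{-1}f_1\sigma_1)$.

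The length $|g[\eps]|$ is least exactly for the four selections with constant entries. They give the four distinct braids $1$, $f_r$, $f_r^{-1}f_1$, $f_1$, multiplied by one power of~$\Delta^2$. Let $u$ and~$u'$ be minimal words for $\beta_r$ and~$\beta'_r$. Using Proposition~\ref{P:Lower} as in the proof of Proposition~\ref{P:Red}, we obtain $u^\flat=g[(\mathbf0,\mathbf0)]\sigma_1$ and $u'^\flat=g[(\mathbf1,\mathbf1)]\sigma_1$.

Each of the fixed words that make up~$\Gamma_v$ becomes a power of~$\Delta^2$ when only the odd strands are kept. So all prefixes of~$u^\flat$ lie within a distance of~$\langle\Delta^2\rangle$ that is bounded independently of~$r$. On the other hand, some prefix of~$u'^\flat$ lies in $f_r\langle\Delta^2\rangle$. These cosets are pairwise distinct, so their distance to~$\langle\Delta^2\rangle$ tends to infinity. As deleting strands does not increase distances, the result follows.
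\end{proof}

\subsection{Remaining questions}

The size of~$n_0$ is mostly due to the weights, and it can surely be reduced. However, our method needs cables and several commuting free subgroups, so it says nothing about small groups, and the complexity of the problem in~$B_4$ remains open. The method also relies on the fact that deleting strands never creates letters. This fails for the band generators of Birman, Ko, and Lee, for which the corresponding question \cite[\S1.9.2]{Grb} is not settled here.

\end{document}
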